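\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Var}{\operatorname{Var}}

\title[Existence of $H$-Brownian Gibbs line ensembles]{Existence of $H$-Brownian Gibbs line ensembles and the Keller--Osserman condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which convex interactions $H$ admit an infinite $H$-Brownian Gibbs line ensemble whose top curve is tight around a parabola. Under a mild regularity assumption, such an ensemble exists if and only if $\int^\infty H(x)^{-1/2}\,dx<\infty$, and it can then be taken stationary after a parabolic shift. This gives analogues of the KPZ line ensemble without exact solvability. For interactions of at least quadratic growth that fail the condition, we find the order at which the fluctuations of $N$ curves diverge with $N$.
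\end{abstract}

\maketitle

\section{Introduction}

How strongly must neighboring Brownian curves repel one another for an infinite stack of them, with a parabolic top curve, to exist? Two such stacks are well known. In the Airy line ensemble \cite{CH14} the repulsion is a hard core, and in the KPZ line ensemble \cite{CH16} it is exponential. Both were constructed from exactly solvable models and, to our knowledge, no other interaction was known to admit one. Our main result (Theorem~\ref{thm:main}) answers the question with a necessary and sufficient condition. Its proof uses no exact formula.

We work with the following interactions.

\begin{defn}\label{def:H}
A \emph{Hamiltonian} is a nonconstant, nondecreasing, convex $C^2$ function $H:\R\to[0,\infty)$. It is \emph{regular} if $H''$ is bounded on $(-\infty,0]$ and, on some half-line $[x_0,\infty)$ where $H,H'>0$,
\[
H''\text{ and }H''/H'\text{ are monotone},\qquad H''/(H')^{5/4}\text{ is bounded}.
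\]
A regular Hamiltonian is \emph{stiff} if $x_0$ can be chosen so that $H''$ is also positive and nondecreasing on $[x_0,\infty)$.
\end{defn}

A \emph{line ensemble} is a random sequence $\LL=(\LL_k)_{k\in\N}$ of continuous functions on $\R$. Its \emph{gaps} are $Y_k=\LL_{k+1}-\LL_k$. We say that the top $k$ curves are \emph{$H$-Gibbs} if the following holds for all $a<b$. Given the values of $\LL$ outside $\{1,\dots,k\}\times(a,b)$, the curves $\LL_1,\dots,\LL_k$ on $[a,b]$ have the law of independent standard Brownian bridges between their endpoints, reweighted in proportion to
\begin{equation}\label{eq:weight}
\exp\Big(-\sum_{i=1}^k\int_a^b H(Y_i(t))\,dt\Big).
\end{equation}
The ensemble has the \emph{$H$-Brownian Gibbs property} if this holds for every $k$. The resampling rule of \cite{CH16} for other blocks of curves follows by further conditioning.

\begin{thm}\label{thm:main}
Let $H$ be a regular Hamiltonian and let $c>0$. The following are equivalent.
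\begin{enumerate}
\item[(i)] $H$ satisfies the Keller--Osserman condition
\begin{equation}\label{eq:KO}
\int_{x_0}^\infty\frac{dx}{\sqrt{H(x)}}<\infty .
\end{equation}
\item[(ii)] There is a line ensemble $\LL$ with the $H$-Brownian Gibbs property such that the process $t\mapsto(\LL_k(t)+ct^2/2)_{k\in\N}$ is stationary.
\item[(iii)] There is a line ensemble $\LL$ with the $H$-Brownian Gibbs property such that the random variables $\LL_1(t)+ct^2/2$, $t\in\R$, are tight.
\end{enumerate}
\end{thm}

\begin{rem}
The conditions at $+\infty$ in Definition~\ref{def:H} hold whenever $H$ is given for large $x$ by a logarithmico-exponential expression. Indeed, all such expressions are eventually monotone \cite{Har}, and $H''/(H')^{5/4}$ is integrable at $+\infty$. The ensemble therefore exists for $H(x)=\max(x,0)^p$ with $p>2$, for finite sums of increasing exponentials, and for $H(x)=\exp(e^x)$. If $H(x)=x^2(\log x)^\beta$ for large $x$, it exists exactly when $\beta>2$. When $H''$ is bounded we prove more: no line ensemble at all has the $H$-Brownian Gibbs property.
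\end{rem}

Our second result describes the ensemble that we construct. A regular Hamiltonian either is stiff or has bounded second derivative, so \eqref{eq:KO} forces it to be stiff. For stiff $H$ put $p_0=H'(x_0)$. Let $\xi:[p_0,\infty)\to[x_0,\infty)$ be the inverse of $H'$, extended by $\xi(p)=x_0$ for $p<p_0$. Define
\begin{equation}\label{eq:U}
\kappa(p)=H''(\xi(p)),\qquad U_k(y)=H(y)-cky-\min_{z\in\R}\big(H(z)-ckz\big).
\end{equation}
The function $\kappa$ is positive and nondecreasing. Since $H'$ increases from $0$ to $\infty$, the minimum is attained and $U_k$ grows at least linearly in both directions. Throughout, $C$ denotes a constant that depends only on $H$ and $c$, and $C_k$ may also depend on $k$.

\begin{thm}\label{thm:props}
Let $H$ be a regular Hamiltonian satisfying \eqref{eq:KO} and let $c>0$. There is an ensemble as in Theorem~\ref{thm:main}(ii) such that each $\LL_k(0)$ has finite variance, $\E\,U_k(Y_k(0))\le 11(ck)^{2/3}$ for all $k$, and, for all large $k$,
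\begin{equation}\label{eq:deep}
\Var\LL_k(0)\le C\sum_{j\ge k}\frac{1}{(j-k+1)\sqrt{\kappa(cj/2)}} .
\end{equation}
The right side of \eqref{eq:deep} tends to $0$ as $k\to\infty$.
\end{thm}

\subsection{Proof sketch}
We first give the heuristic behind \eqref{eq:KO}. Adding $ct^2/2$ to the curves turns their curvature into a downward force $c$ on each of them. The $k$-th gap carries the load of $k$ curves, so $H'(Y_k)\approx ck$, and it acts as a spring of stiffness $\kappa(ck)$. The ensemble should thus resemble a Gaussian free field on $\N\times\R$ with conductance $\kappa(ck)$ between levels $k$ and $k+1$. The resistance of this network from a point of level $1$ to level $N+1$ has order
\begin{equation}\label{eq:Lambda}
\Lambda_N=\sum_{k=1}^N\frac1{k\sqrt{\kappa(ck)}},
\end{equation}
and $\Lambda_N$ is bounded exactly when \eqref{eq:KO} holds (Lemma~\ref{lem:KO}).

For existence we take a limit of stationary systems of $N$ curves. The difficulty is that $H''$ is small or zero where the curves are far apart, so there is no uniform convexity to use. We show that removing the $k$-th spring lowers the ground state energy by at most $11(ck)^{2/3}$, whatever the value of $N$. This gives an exponential bound on the time that $Y_k$ spends where $H''$ is too small. The Brascamp--Lieb inequality, with the resulting random conductances, then bounds the variance.

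For non-existence we use a Mermin--Wagner deformation. Its cost involves many gaps, while (iii) gives information only about the top curve at single times. We close this gap by induction on $k$. A resampling argument upgrades control at a mesh of times to uniform control of $\LL_1+\dots+\LL_k$. A balance of forces then passes the control to the next curve.

\subsection{Results for finitely many curves}\label{sec:finite}
Let $H$ be stiff. For $x\in\R^N$ put $x_{N+1}=0$, $y_k=x_{k+1}-x_k$, and
\begin{equation}\label{eq:V}
V_N(x)=\sum_{k=1}^NU_k(y_k)=\sum_{k=1}^N\big(H(y_k)+cx_k\big)+\text{const}.
\end{equation}
This potential is convex, nonnegative, and grows at least linearly. We use some standard facts about the operator $-\frac12\Delta+V_N$; see \cite{Sim}. Its semigroup is Hilbert--Schmidt. Its lowest eigenvalue $\mathcal E$ is simple and has a positive, normalized $C^2$ eigenfunction $\psi$. There is a stationary reversible diffusion $X^N$ solving $dX=\nabla\log\psi(X)\,dt+dB$, whose law on $[a,b]$ has density
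\begin{equation}\label{eq:FK}
\psi(X(a))\,\psi(X(b))\exp\Big(\mathcal E(b-a)-\int_a^bV_N(X(t))\,dt\Big)
\end{equation}
with respect to Brownian motion started from Lebesgue measure. We set $X^N_k\equiv0$ for $k>N$. Thus $X^N$ describes $N$ curves with equal area tilts above a flat floor.

\begin{thm}\label{thm:finite}
Let $H$ be stiff, let $c>0$, and put $I_N=1+\int_{x_0}^{\xi(cN)}H(x)^{-1/2}dx$. Then $\Var X_1^N(0)\le CI_N$ for all $N$. If \eqref{eq:KO} fails, then also $\Var X_1^N(0)\ge C^{-1}I_N$.
\end{thm}

For example, suppose $H(x)=x^2(\log x)^\beta$ for large $x$. The variance has order $(\log N)^{1-\beta/2}$ for $0\le\beta<2$, has order $\log\log N$ for $\beta=2$, and is bounded for $\beta>2$.

\subsection{Previous work and further directions}
Corwin and Hammond \cite{CH16} formulated the $H$-Brownian Gibbs property for general $H$ and constructed the KPZ line ensemble, for which $H(x)=e^x$. They point out that its existence is not clear a priori and rests on the solvability of the O'Connell--Yor polymer and the KPZ equation. Its parabolic stationarity is due to Nica \cite{Nic}.

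Later work has treated more general interactions, but conditionally. The tightness theorems for discrete ensembles in \cite{BCD,DW} assume control of the top curve around a parabola. Dimitrov \cite{Dim} proved that an $H$-Brownian Gibbs ensemble is determined by its top curve for a class of $H$ that includes $(x^2+4)e^x$ and sums of exponentials. Theorem~\ref{thm:main} supplies infinite ensembles for these examples.

The closest work to ours is that of Dauvergne and Syed \cite{DS}, who locate the deep curves of the KPZ line ensemble. They prove the force balance $\E\,e^{Y_k}=ck$ for that ensemble, by an integration by parts formula for general $H$. They also study finitely many curves above a parabola through the potentials $U_k$ with $H(x)=e^x$. Both ideas appear below. Their paper takes the existence of the ensemble as its starting point.

Non-integrable ensembles with hard-core repulsion and geometrically growing area tilts were constructed in \cite{CIW}. Their Gibbs property depends on the index of the curve. With equal tilts, the hard-core analogue of $X^N$ is determinantal and converges to the Airy line ensemble \cite{FS,DSe}.

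Our tools come from several sources. Localizing random surfaces by the Brascamp--Lieb inequality \cite{BL} is classical; see \cite{MP} for potentials that are not uniformly convex. The two-sided form of the Mermin--Wagner argument is Pfister's \cite{Pfi}. Lemma~\ref{lem:mesh} adapts the stopping domain argument of \cite{CH14}, as used on a mesh by Corwin and Ghosal \cite{CG}. Condition \eqref{eq:KO} is named after the criterion of \cite{Kel,Oss} for boundary blow-up in the equation $\Delta u=H'(u)$.

We do not prove uniqueness. In particular, we do not identify our ensemble for $H(x)=e^x$ with the KPZ line ensemble. We expect the ensemble in (ii) to be unique up to an independent constant shift, by analogy with the theorem of \cite{AH} for the Airy line ensemble and the conjecture of \cite{DS} for $H(x)=e^x$. We also do not treat the limit $c\to0$, or Hamiltonians that are not regular.

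\smallskip
\noindent\textbf{Outline.} Section~\ref{sec:tools} collects tools. Section~\ref{sec:exist} proves Theorem~\ref{thm:props}, and with it (i)$\Rightarrow$(ii), as well as the upper bound in Theorem~\ref{thm:finite}. The implication (ii)$\Rightarrow$(iii) is immediate. Section~\ref{sec:non} proves (iii)$\Rightarrow$(i) and the lower bound in Theorem~\ref{thm:finite}.

\section{Gibbs line ensembles}\label{sec:tools}

A pair of random times $\mathfrak a<\mathfrak b$ is a \emph{stopping domain} for the top $k$ curves if, for all $a<b$, the event $\{\mathfrak a\le a,\mathfrak b\ge b\}$ is determined by the values of $\LL$ outside $\{1,\dots,k\}\times(a,b)$.

\begin{prop}[{\cite[Lemmas 2.5 and 2.6]{CH16}}]\label{prop:CH}
Let $H$ be a Hamiltonian.
\begin{enumerate}
\item Under the $H$-Brownian Gibbs property, the resampling rule \eqref{eq:weight} remains valid when $(a,b)$ is replaced by a stopping domain.
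\item For continuous $g$, a Brownian bridge $B$ on $[a,b]$ reweighted by $\exp(-\int_a^bH(g-B))$ stochastically dominates the unweighted bridge with the same endpoints.
\end{enumerate}
\end{prop}

Write $\Sigma_k=\LL_1+\dots+\LL_k$. The next lemma says that $\Sigma_k$ is concave up to Brownian errors.

\begin{lemma}\label{lem:chord}
Let $\LL$ have the $H$-Brownian Gibbs property. Let $(\mathfrak a,\mathfrak b)$ be a stopping domain for the top $k$ curves with $\mathfrak b-\mathfrak a\le L$, and let $\ell$ be the affine function equal to $\Sigma_k$ at $\mathfrak a$ and $\mathfrak b$. Then for $z>0$,
\[
\PP\Big(\min_{[\mathfrak a,\mathfrak b]}(\Sigma_k-\ell)\le-z\Big)\le e^{-2z^2/(kL)}.
\]
\end{lemma}

\begin{proof}
Use Proposition~\ref{prop:CH}(1). For independent bridges, the mean $M=\Sigma_k/k$ is independent of $(\LL_i-M)_{i\le k}$. Given these differences, the weight \eqref{eq:weight} is proportional to $\exp(-\int H(g-M))$, where $g=\LL_{k+1}-(\LL_k-M)$. By Proposition~\ref{prop:CH}(2) and Brownian scaling, $\Sigma_k-\ell$ dominates a bridge from $0$ to $0$ with variance $k$ per unit time. The reflection principle gives the bound.
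\end{proof}

\begin{lemma}\label{lem:shift}
Suppose that the top $K$ curves of $\LL$ are $H$-Gibbs. Let $u_1,\dots,u_K$ be continuous, piecewise $C^2$ and compactly supported, and let $u_k=0$ for $k>K$. Put $v_k=u_{k+1}-u_k$ and
\[
\Delta_u=-\sum_{k\le K}\Big(\int u_k'\,d\LL_k+\frac12\int (u_k')^2dt+\int\big[H(Y_k+v_k)-H(Y_k)\big]dt\Big).
\]
Then $\E[F(\LL+u)e^{\Delta_u}]=\E[F(\LL)]$ for every bounded measurable $F$.
\end{lemma}

\begin{proof}
Resample the top $K$ curves on an interval that contains the supports, and apply the Cameron--Martin formula to the bridges.
\end{proof}

We need the following path version of the Brascamp--Lieb inequality.

\begin{lemma}\label{lem:BL}
Let $V:\R^N\to[0,\infty)$ be convex and $C^2$. Let $\nu$ be the law of a Brownian bridge $\omega:[-T,T]\to\R^N$ with given endpoints, reweighted by $\exp(-\int V(\omega))$. Then $\Var_\nu\omega_k(0)\le\E_\nu\mathcal R(\omega)$, where
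\[
\mathcal R(\omega)=\sup_{h}\frac{h_k(0)^2}{\int_{-T}^T\big(|h'|^2+\langle h,\nabla^2V(\omega)h\rangle\big)dt}
\]
and the supremum is over nonzero $h\in H_0^1([-T,T];\R^N)$.
\end{lemma}

\begin{proof}
In the weight, replace $\omega$ by its linear interpolation $\omega^n$ on the mesh $2^{-n}T\mathbb Z$. The values on the mesh then have a density $e^{-S}$. The Hessian of $S$ is the denominator above, evaluated at $\omega^n$ and restricted to piecewise linear $h$. By \cite[Theorem 4.1]{BL}, a linear functional $f$ has variance at most the mean of $\langle\nabla f,(\nabla^2S)^{-1}\nabla f\rangle$. For $f=\omega_k(0)$ this quantity is at most $\mathcal R(\omega^n)$. The function $\mathcal R$ is bounded by $T/2$ and is continuous in the uniform norm, and the weights are bounded by $1$. Let $n\to\infty$ and use dominated convergence.
\end{proof}

Finally we compare $\Lambda_N$ from \eqref{eq:Lambda} with $I_N$.

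\begin{lemma}\label{lem:KO}
If $H$ is stiff, then $C^{-1}I_N\le\Lambda_N\le CI_N$. In particular, $\Lambda_N$ is bounded if and only if \eqref{eq:KO} holds.
\end{lemma}

\begin{proof}
Since $\kappa$ is nondecreasing, $\Lambda_N$ is within a constant of $\int_c^{cN}dp/(p\sqrt{\kappa(p)})$. Substituting $p=H'(x)$ shows that it is within a constant of $\int_{x_0}^{\xi(cN)}\sqrt{H''}/H'\,dx$. Also $\Lambda_N\ge\Lambda_1>0$.

For $x\ge x_0$ we have $H'(x)^2-p_0^2=2\int_{x_0}^xH'H''\le2H(x)H''(x)$. Hence $H^{-1/2}\le\sqrt3\,\sqrt{H''}/H'$ for large $x$, which gives the lower bound. The upper bound follows from the arithmetic-geometric mean inequality and an integration by parts:
\[
\frac{\sqrt{H''}}{H'}\le\frac1{2\sqrt H}+\frac{\sqrt H\,H''}{2(H')^2},\qquad
\int_{x_0}^x\frac{\sqrt H\,H''}{(H')^2}\le\frac{\sqrt{H(x_0)}}{p_0}+\frac12\int_{x_0}^x\frac1{\sqrt H}.\qedhere
\]
\end{proof}

\section{Existence under the Keller--Osserman condition}\label{sec:exist}

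In this section $H$ is stiff, $Y_k=X^N_{k+1}-X^N_k$, and $e_k=11(ck)^{2/3}$. We state two estimates that are uniform in $N$, deduce the theorems, and then prove the estimates.

\begin{prop}\label{prop:gap}
For $1\le k\le N$ and $s<t$,
\begin{align}
\E\exp\Big(\int_s^tU_k(Y_k(r))\,dr\Big)&\le e^{e_k(t-s)},\label{eq:gap}\\
\E\,H'(Y_k(0)-1)&\le ck,\label{eq:forceN}\\
\E\,|X^N_k(t)-X^N_k(s)|^4&\le3(t-s)^2.\label{eq:incr}
\end{align}
\end{prop}

\begin{prop}\label{prop:var}
There is $k_0=k_0(H,c)$ such that, for $k_0\le k\le N$,
\[
\Var X^N_k(0)\le C\sum_{j=k}^N\frac1{(j-k+1)\sqrt{\kappa(cj/2)}}.
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm:props} and of the upper bound in Theorem~\ref{thm:finite}}
By \eqref{eq:gap}, Jensen's inequality and stationarity, $\E\,U_k(Y_k(0))\le e_k$. Next, write
\[
|Y_k(0)|\le\int_0^1|Y_k(t)|\,dt+\int_0^1|Y_k(t)-Y_k(0)|\,dt .
\]
Since $U_k$ grows at least linearly, \eqref{eq:gap} bounds an exponential moment of the first integral. With \eqref{eq:incr} this gives
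\begin{equation}\label{eq:L2}
\E\,Y_k(0)^2\le C_k\qquad\text{for all }N\ge k.
\end{equation}
For $N\ge k_0$ we have $X_1^N=X^N_{k_0}-\sum_{j<k_0}Y_j$. So Proposition~\ref{prop:var}, \eqref{eq:L2}, and Lemma~\ref{lem:KO} with $c/2$ in place of $c$ give $\Var X_1^N(0)\le CI_N$. The finitely many $N<k_0$ are covered by \eqref{eq:L2}. This is the upper bound in Theorem~\ref{thm:finite}.

Now put $m_N=\E X_1^N(0)$ and
\begin{equation}\label{eq:LN}
\LL^N_k(t)=X^N_k(t)-m_N-ct^2/2 .
\end{equation}
By \eqref{eq:V}, \eqref{eq:FK} and the Markov property, the top $k\le N$ curves of $X^N$ are resampled with the weight \eqref{eq:weight} multiplied by $\exp(-c\sum_{i\le k}\int_a^bX_i^N)$. By the Cameron--Martin formula, this extra factor adds $c(t-a)(t-b)/2$ to each bridge. Hence the top $k$ curves of $\LL^N$ are $H$-Gibbs for every $k\le N$.

Assume \eqref{eq:KO}. Then $I_N$ is bounded, so by \eqref{eq:L2} each sequence $(\LL^N_k(0))_N$ is bounded in $L^2$. By \eqref{eq:incr} and Kolmogorov's criterion, $(\LL^N)_N$ is tight for locally uniform convergence on $\N\times\R$. Let $\LL$ be a subsequential limit. Then $\LL+ct^2/2$ is stationary.

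The weight \eqref{eq:weight} is continuous and takes values in $(0,1]$. Writing each bridge as an affine function plus a bridge from $0$ to $0$, we see that the resampling kernel is weakly continuous in the endpoints and in $\LL_{k+1}$. Therefore $\LL$ inherits the $H$-Brownian Gibbs property.

The moment bounds in Theorem~\ref{thm:props} follow from Fatou's lemma. The sum in \eqref{eq:deep} equals $\sum_{i\ge1}i^{-1}\kappa(c(i+k-1)/2)^{-1/2}$. It is finite at $k=1$ by Lemma~\ref{lem:KO}, and $\kappa$ increases to $\infty$. So it tends to $0$ by dominated convergence. \qed

\subsection{Proof of Proposition~\ref{prop:gap}}
Let $A=-\frac12\Delta+\sum_{j\ne k}U_j(y_j)$, with quadratic form $Q$. Translating $x_1,\dots,x_k$ by a common amount changes $y_k$ and no other $y_j$. Hence, for every $a\in\R$, the operator $A+U_k(y_k+a)$ is unitarily equivalent to $-\frac12\Delta+V_N$. Thus, for $g$ in its form domain,
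\begin{equation}\label{eq:transl}
Q(g)+\int U_k(y_k+a)\,g^2\,dx\ge\mathcal E\|g\|_2^2 .
\end{equation}

\smallskip\noindent\emph{Proof of \eqref{eq:gap}.}
We use a continuous form of IMS localization. Let $z$ minimize $U_k$ and put $w=(ck)^{-1/3}$. Let $\varphi(y)=\sqrt{2/w}\,\sin(\pi(z-y)/w)$ on $[z-w,z]$, and $\varphi=0$ elsewhere. Since $H$ is nondecreasing, $U_k\le ckw$ on $[z-w,z]$. Therefore
\[
\int\varphi^2=1,\qquad\int\varphi\varphi'=0,\qquad\int\big((\varphi')^2+U_k\varphi^2\big)\le\frac{\pi^2}{w^2}+ckw\le e_k .
\]
For $f\in C_c^\infty(\R^N)$, apply \eqref{eq:transl} to $g(x)=f(x)\varphi(y_k+a)$ and integrate over $a\in\R$. The cross term in $|\nabla g|^2$ integrates to zero, and $|\nabla y_k|^2\le2$. We obtain $Q(f)+e_k\|f\|_2^2\ge\mathcal E\|f\|_2^2$. Since $C_c^\infty$ is a form core, $A\ge\mathcal E-e_k$. By \eqref{eq:FK} and the Feynman--Kac formula, the left side of \eqref{eq:gap} equals
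\[
e^{\mathcal E(t-s)}\langle\psi,e^{-(t-s)A}\psi\rangle\le e^{e_k(t-s)}.
\]

\smallskip\noindent\emph{Proof of \eqref{eq:forceN}.}
Take $g=\psi$ in \eqref{eq:transl}. For $a=0$ there is equality. The choice $a=-1$ is allowed because $U_k(y-1)\le U_k(y)+ck$. Subtracting gives $\E[H(Y_k(0))-H(Y_k(0)-1)]\le ck$, and \eqref{eq:forceN} follows by convexity.

\smallskip\noindent\emph{Proof of \eqref{eq:incr}.}
We use the Lyons--Zheng decomposition \cite{LZ}. By reversibility, both of
\[
\pm\big(X^N(t)-X^N(s)\big)-\int_s^t\nabla\log\psi(X^N(r))\,dr
\]
have the law of a standard Brownian increment over time $t-s$. Their difference is $2(X^N(t)-X^N(s))$. Apply the triangle inequality in $L^4$. \qed

\subsection{Proof of Proposition~\ref{prop:var}}
Put $\rho_j=1/\kappa(cj/2)$, a nonincreasing sequence. For $cj/2\ge p_0$, put $a_j=\xi(cj/2)$ and $b_j=U_j(a_j)$. Then $H''\ge1/\rho_j$ on $[a_j,\infty)$ and $U_j\ge b_j$ on $(-\infty,a_j]$. Regularity gives $\kappa(p)\le Cp^{5/4}$ for $p\ge p_0$, so
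\[
b_j=\int_{cj/2}^{cj}\frac{cj-p}{\kappa(p)}\,dp\ge C^{-1}j^{3/4},\qquad\sqrt{\rho_j}\ge C^{-1}j^{-5/8}.
\]
Since $e_j=O(j^{2/3})$, we can choose $k_0\ge2p_0/c$ such that
\begin{equation}\label{eq:k0}
\sqrt{\rho_j}\,\big(b_j/2-e_j\big)\ge1\qquad\text{for all }j\ge k_0 .
\end{equation}
For compactly supported $g\in H^1(\R)$, write
\[
\langle g\rangle_\tau=\frac1\tau\int_0^\tau g\,dt,\qquad\langle g\rangle_0=g(0),\qquad
\mathcal N_j(g)^2=\int_\R\big((g')^2+H''(Y_j)g^2\big)dt .
\]
The next lemma takes the place of uniform convexity.

\begin{lemma}\label{lem:onegap}
For $k_0\le j\le N$ and $\tau>0$, there is a random variable $Z$ with $\E Z^2\le C\rho_j/\tau$ such that, almost surely, $|\langle g\rangle_\tau|\le Z\,\mathcal N_j(g)$ for all $g$.
\end{lemma}

\begin{proof}
Let $G=\{t:Y_j(t)\ge a_j\}$ and $\ell_n=2^n\sqrt{\rho_j}$ for $n\ge0$. Suppose $G$ covers less than half of $[t,t+\ell_n]$. Then the integral of $U_j(Y_j)$ over this interval is at least $b_j\ell_n/2$. By \eqref{eq:gap} and \eqref{eq:k0}, this has probability at most $\exp(-2^n)$.

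Let $n(t)$ be the least $n$ such that $G$ covers at least half of $[t,t+\ell_n]$. Put $S_n=\{t\in[0,\tau]:n(t)=n\}$. Almost surely these sets cover almost all of $[0,\tau]$, and $\E|S_n|\le\tau\exp(1-2^{n-1})$.

For $t\in S_n$, comparing $g(t)$ with the values of $g$ on $G\cap[t,t+\ell_n]$ gives
\[
|g(t)|\le\frac2{\ell_n}\int_t^{t+\ell_n}\mathbf 1_G|g|+\int_t^{t+\ell_n}|g'| .
\]
By Young's inequality, the right side has $L^2(\R,dt)$ norm at most
\[
2\|\mathbf 1_Gg\|_2+\ell_n\|g'\|_2\le3\cdot2^n\sqrt{\rho_j}\,\mathcal N_j(g).
\]
Applying Cauchy--Schwarz on each $S_n$, we may therefore take
\[
Z=\frac{3\sqrt{\rho_j}}\tau\sum_{n\ge0}2^n|S_n|^{1/2}.
\]
Minkowski's inequality gives $\E Z^2\le C\rho_j/\tau$.
\end{proof}

Fix $k_0\le k\le N$. Put $\tau_{k-1}=0$ and $\tau_j=\sqrt{\rho_k}+\dots+\sqrt{\rho_j}$ for $j\ge k$. Let $Z_j$ be given by Lemma~\ref{lem:onegap} with $\tau=\tau_j$. Take $h\in H^1_0([-T,T];\R^N)$, extend it by zero, and set $h_{N+1}=0$. Telescoping gives
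\begin{equation}\label{eq:tele}
h_k(0)=\sum_{j=k}^N\big(\langle h_j\rangle_{\tau_{j-1}}-\langle h_j\rangle_{\tau_j}\big)+\sum_{j=k}^N\langle h_j-h_{j+1}\rangle_{\tau_j}.
\end{equation}
For $0\le\sigma<\tau$, the difference $\langle g\rangle_\tau-\langle g\rangle_\sigma$ is the integral of $g'$ against a kernel on $[0,\tau]$ with values in $[0,(\tau-\sigma)/\tau]$. So the $j$-th term of the first sum is at most $\sqrt{\rho_j/\tau_j}\,\|h_j'\|_2$ in absolute value. The $j$-th term of the second sum is at most $Z_j\,\mathcal N_j(h_j-h_{j+1})$ in absolute value.

We have $\sum_j\|h_j'-h_{j+1}'\|_2^2\le4\sum_j\|h_j'\|_2^2$ and $\langle h,\nabla^2V_Nh\rangle=\sum_jH''(y_j)(h_j-h_{j+1})^2$. Applying Cauchy--Schwarz to \eqref{eq:tele}, the function $\mathcal R$ of Lemma~\ref{lem:BL} satisfies
\[
\mathcal R(X^N)\le5\sum_{j=k}^N\Big(\frac{\rho_j}{\tau_j}+Z_j^2\Big).
\]
Let $\mu_T=\E[X_k^N(0)\mid X^N(-T),X^N(T)]$. By \eqref{eq:FK}, Lemma~\ref{lem:BL} applies to the conditional law. Since $\tau_j\ge(j-k+1)\sqrt{\rho_j}$, for every $T$ we get
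\begin{equation}\label{eq:cond}
\E\big(X_k^N(0)-\mu_T\big)^2\le C\sum_{j=k}^N\frac{\sqrt{\rho_j}}{j-k+1}=:W .
\end{equation}

It remains to remove the conditioning, with $N$ fixed. Let $\mathsf m=\psi^2dx$. The density of $(X^N(0),X^N(T))$ with respect to $\mathsf m^{\otimes2}$ tends to $1$ in $L^2$, because the semigroup is Hilbert--Schmidt and $\mathcal E$ is simple. By the Markov property, the law of $(X^N(-T),X^N(0),X^N(T))$ converges to $\mathsf m^{\otimes3}$ in total variation. So \eqref{eq:cond} implies that, for every $M>0$,
\[
\inf_{a\in\R}\E\big[(X_k^N(0)-a)^2\wedge M\big]\le W .
\]
As $M\to\infty$, near-minimizers $a$ stay bounded. Fatou's lemma gives $\Var X^N_k(0)\le W$. \qed

\section{Non-existence when the Keller--Osserman condition fails}\label{sec:non}

Put $H^*(y)=\max_{|z|\le1}H''(y+z)$. The first proposition is the Mermin--Wagner estimate. The second controls the gaps that enter its cost.

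\begin{prop}\label{prop:MW}
Let $d_1\ge\dots\ge d_K>0$, $\Lambda=\sum_{k\le K}d_k/k$, and $0<s\le\Lambda/d_1$. There are deterministic, continuous, compactly supported functions $v_1,\dots,v_K$ satisfying
\begin{equation}\label{eq:vk}
\sum_{k\le K}d_k^{-2}\int v_k^2\,dt\le\frac{2s^2}\Lambda
\end{equation}
and having the following property. Suppose that the top $K$ curves of $\LL$ are $H$-Gibbs, and set
\[
\mathcal C(t_0)=\frac{2s^2}\Lambda+\sum_{k\le K}\int v_k(t-t_0)^2H^*(Y_k(t))\,dt .
\]
If $\PP(\mathcal C(t_0)>1)\le\frac12$, then $\PP(\LL_1(t_0)\in J)\le\frac34$ for every interval $J$ of length less than $s$.
\end{prop}

\begin{prop}\label{prop:force}
Let $H$ be stiff and let $\LL$ be as in Theorem~\ref{thm:main}(iii). For every $k$,
\[
\lim_{T\to\infty}\PP\Big(\frac1T\int_{-T}^TH'(Y_k(t)-1)\,dt\le4ck\Big)=1 .
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main} and of the lower bound in Theorem~\ref{thm:finite}}
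Only (iii)$\Rightarrow$(i) remains to be shown in Theorem~\ref{thm:main}. Assume that \eqref{eq:KO} fails.

Suppose first that $H''$ is bounded, and let $\LL$ have the $H$-Brownian Gibbs property. Fix any $s>0$ and take $d_k=1$. For large $K$ we have $s\le\Lambda$ and $\mathcal C(0)\le Cs^2/\Lambda\le1$. Thus $\PP(\LL_1(0)\in J)\le\frac34$ for every bounded interval $J$, which is impossible.

From now on $H$ is stiff. The function $H''/H'$ is nonincreasing on $[x_0,\infty)$, since otherwise $H$ would grow at least exponentially and \eqref{eq:KO} would hold. We claim that
\begin{equation}\label{eq:Hstar}
H^*(y)\le C\kappa(ck)\Big(1+\frac{H'(y-1)}k\Big)\qquad\text{for all }y\in\R,\ k\in\N.
\end{equation}
For $y\le x_0+1$ the left side is bounded, and $\kappa\ge\kappa(p_0)>0$. For $y>x_0+1$, put $\lambda=H''(x_0)/p_0$. Then $H'(y+1)\le e^{2\lambda}H'(y-1)$, and so
\[
H^*(y)=H''(y+1)\le e^{2\lambda}H''(y-1)=e^{2\lambda}\kappa\big(H'(y-1)\big).
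\]
Finally, $\kappa(p)$ is nondecreasing and $\kappa(p)/p$ is nonincreasing. Hence $\kappa(q)\le\kappa(p)(1+q/p)$ for all $p,q>0$. Taking $p=ck$ proves \eqref{eq:Hstar}.

We apply Proposition~\ref{prop:MW} with $d_k=\kappa(ck)^{-1/2}$, so that $\Lambda=\Lambda_K$. By \eqref{eq:vk} and \eqref{eq:Hstar},
\begin{equation}\label{eq:cost}
\mathcal C(t_0)\le\frac{Cs^2}{\Lambda_K}+C\sum_{k\le K}d_k^{-2}\int v_k(t-t_0)^2\,\frac{H'(Y_k(t)-1)}k\,dt .
\end{equation}
Here $C$ does not depend on $K$ or $s$.

\smallskip\noindent\emph{The lower bound in Theorem~\ref{thm:finite}.}
Take $K=N$ and the ensemble $\LL^N$ of \eqref{eq:LN}. By \eqref{eq:forceN}, \eqref{eq:vk} and \eqref{eq:cost}, $\E\,\mathcal C(0)\le Cs^2/\Lambda_N$. Let $s=\delta\sqrt{\Lambda_N}$. Since $\Lambda_N\ge d_1$, we can fix $\delta>0$, independent of $N$, such that $s\le\Lambda_N/d_1$ and $\E\,\mathcal C(0)\le\frac12$. Proposition~\ref{prop:MW} then gives $\PP(|X_1^N(0)-m_N|>s/3)\ge\frac14$. Hence $\Var X^N_1(0)\ge\delta^2\Lambda_N/36$, and Lemma~\ref{lem:KO} completes the proof.

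\smallskip\noindent\emph{Failure of (iii).}
Suppose that $\LL$ is as in (iii). By tightness there is $s$ such that, for every $t_0$, the variable $\LL_1(t_0)$ lies in some interval of length less than $s$ with probability greater than $\frac34$.

For fixed $K$, let $\Omega_T$ be the event that $\frac1{2T}\int_{-2T}^{2T}H'(Y_k-1)\,dt\le4ck$ for all $k\le K$. By Proposition~\ref{prop:force}, $\PP(\Omega_T)\to1$. Once $[-T,T]$ contains the supports of the $v_k$, averaging \eqref{eq:cost} over $t_0$ and using \eqref{eq:vk} gives
\[
\frac1{2T}\int_{-T}^T\mathcal C(t_0)\,dt_0\le\frac{Cs^2}{\Lambda_K}\qquad\text{on }\Omega_T .
\]
By Lemma~\ref{lem:KO}, we can fix $K$ so large that the right side is at most $\frac14$ and $s\le\Lambda_K/d_1$. Then
\[
\frac1{2T}\int_{-T}^T\PP(\mathcal C(t_0)>1)\,dt_0\le\frac14+\PP(\Omega_T^c)<\frac12
\]
for large $T$. So some $t_0$ satisfies the hypothesis of Proposition~\ref{prop:MW}. This contradicts the choice of $s$. \qed

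\subsection{Proof of Proposition~\ref{prop:MW}}
Put $r_1=0$ and $r_{k+1}=r_k+d_k$. Define a continuous function $g$ on $[0,\infty)$ by $g(0)=1$ and
\[
g'=-\frac1{k\Lambda}\ \text{ on }(r_k,r_{k+1})\text{ for }k\le K,\qquad g=0\ \text{ on }[r_{K+1},\infty).
\]
This is consistent by the definition of $\Lambda$. With $G_k=\int_{r_k}^\infty(g')^2$, we have
\[
\sum_{k\le K}G_k=\sum_{j\le K}\frac{j\,d_j}{(j\Lambda)^2}=\frac1\Lambda .
\]
Set $u_k(t)=s\,g(r_k+|t|)$ for $k\le K$, $u_k=0$ for $k>K$, and $v_k=u_{k+1}-u_k$. Then $u_1(0)=s$ and $\sum_k\int(u_k')^2=2s^2/\Lambda$. Moreover,
\[
v_k(t)=s\int_0^{d_k}g'(r_k+r+|t|)\,dr .
\]
It follows that $|v_k|\le sd_1/\Lambda\le1$ and $\int v_k^2\le2s^2d_k^2G_k$. This proves \eqref{eq:vk}.

Translate $u$ and $v$ by $t_0$, and apply Lemma~\ref{lem:shift} to $u$ and to $-u$. The terms linear in $\LL$ cancel in $\Delta_u+\Delta_{-u}$. Also $H(y+v)+H(y-v)-2H(y)\le v^2H^*(y)$ for $|v|\le1$. Hence $\Delta_u+\Delta_{-u}\ge-\mathcal C(t_0)$.

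Let $q=\PP(\LL_1(t_0)\in J)$, and assume $q\ge\frac12$ since otherwise there is nothing to prove. The intervals $J-s$, $J$ and $J+s$ are disjoint, so
\[
1-q\ge\E\Big[\mathbf 1_{\{\LL_1(t_0)\in J\}}\big(e^{\Delta_u}+e^{\Delta_{-u}}\big)\Big]
\ge2\,\E\Big[\mathbf 1_{\{\LL_1(t_0)\in J\}}e^{-\mathcal C(t_0)/2}\Big]\ge2e^{-1/2}\Big(q-\frac12\Big).
\]
As $2e^{-1/2}>1$, this gives $q\le\frac34$. \qed

\subsection{Proof of Proposition~\ref{prop:force}}
We write w.h.p.\ to mean with probability tending to $1$ as $T\to\infty$. Define
\[
D_k(r)=T^{-2}\Sigma_k(Tr)+ckr^2/2,\qquad D_0=0 .
\]
We will show by induction that $D_k\to0$ in probability, uniformly on compact sets. The following lemma reduces this to finding suitable points in each interval.

\begin{lemma}\label{lem:mesh}
Fix $k$. Suppose that for every $\eta>0$ and every nondegenerate compact interval $J$, w.h.p.\ $\max_JD_k\ge-\eta$ and $\min_JD_k\le\eta$. Then $D_k\to0$ in probability, uniformly on compact sets.
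\end{lemma}

\begin{proof}
Fix $\theta>0$, and put $\eta=(2ck+1)\theta^2$ and $J_i=[i\theta,(i+1)\theta]$. Let $(T\mathfrak a,T\mathfrak b)$ be a stopping domain for the top $k$ curves with $\mathfrak b-\mathfrak a\le4\theta$. On $[\mathfrak a,\mathfrak b]$, the parabola $ckr^2/2$ lies below its chord by at most $2ck\theta^2$. So Lemma~\ref{lem:chord} with $z=\theta^2T^2$ shows that, w.h.p.,
\begin{equation}\label{eq:Dchord}
D_k(r)\ge\frac{\mathfrak b-r}{\mathfrak b-\mathfrak a}D_k(\mathfrak a)+\frac{r-\mathfrak a}{\mathfrak b-\mathfrak a}D_k(\mathfrak b)-\eta\qquad\text{for all }r\in[\mathfrak a,\mathfrak b].
\end{equation}
Below, $\mathfrak a$ is the first point of an interval at which $D_k$ is at least a given level, and $\mathfrak b$ is the last such point of a later interval. If there is no such point, we let $\mathfrak a$ be the right endpoint of its interval, or $\mathfrak b$ the left endpoint of its interval. These choices give stopping domains.

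For a lower bound, take $\mathfrak a\in J_{i-1}$ and $\mathfrak b\in J_{i+1}$, both with level $-\eta$. By hypothesis, both points exist w.h.p. Then \eqref{eq:Dchord} gives $D_k\ge-2\eta$ on $J_i$.

For an upper bound, take $\mathfrak a\in J_i$ with level $12\eta$ and $\mathfrak b\in J_{i+3}$ with level $-\eta$. The point $\mathfrak b$ exists w.h.p. For $r\in J_{i+1}$, the coefficient of $D_k(\mathfrak a)$ in \eqref{eq:Dchord} is at least $\frac14$. If $\mathfrak a$ exists as well, \eqref{eq:Dchord} therefore gives
\[
D_k\ge3\eta-\tfrac34\eta-\eta>\eta\qquad\text{on }J_{i+1}.
\]
By hypothesis this has vanishing probability. Hence w.h.p.\ $D_k<12\eta$ on $J_i$.

A compact set is covered by finitely many $J_i$, and $\theta$ is arbitrary.
\end{proof}

For $k=1$, tightness gives $D_1(r)\to0$ in probability for each $r$. So Lemma~\ref{lem:mesh} applies and starts the induction.

Assume the convergence for $D_1,\dots,D_k$. Let $\varphi:\R\to[0,1]$ be smooth and compactly supported, and put $\varphi_T(t)=\varphi(t/T)$. Apply Lemma~\ref{lem:shift} with $u_1=\dots=u_k=\delta\varphi_T$, where $\delta=\pm1$. Only the $k$-th gap changes, and integration by parts gives
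\[
\frac{\Delta_u}T=\delta\int\varphi''(r)\,T^{-2}\Sigma_k(Tr)\,dr-\frac k{2T^2}\int(\varphi')^2+\frac1T\int\big[H(Y_k)-H(Y_k-\delta\varphi_T)\big]dt .
\]
By the induction hypothesis, the first term tends to $-\delta ck\int\varphi$ in probability. Since $\E e^{\Delta_u}=1$, we have $\PP(\Delta_u>\epsilon T)\le e^{-\epsilon T}$ for every $\epsilon>0$. Convexity gives
\[
H(y)-H(y-\varphi_T)\ge\varphi_TH'(y-1),\qquad H(y+\varphi_T)-H(y)\le\varphi_TH'(y+1).
\]
Taking $\delta=1$ and then $\delta=-1$, we conclude that for every $\epsilon>0$, w.h.p.,
\begin{equation}\label{eq:balance}
\frac1T\int\varphi_TH'(Y_k-1)\,dt\le ck\int\varphi+\epsilon,\qquad
\frac1T\int\varphi_TH'(Y_k+1)\,dt\ge ck\int\varphi-\epsilon .
\end{equation}

Let $J$ be a nondegenerate compact interval, and take a nonzero $\varphi$ supported in $J$. By \eqref{eq:balance}, w.h.p.\ there are $r,r'\in J$ with
\[
H'(Y_k(Tr)-1)\le2ck,\qquad H'(Y_k(Tr')+1)\ge ck/2 .
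\]
Since $H'(+\infty)=\infty$ and $H'(-\infty)=0$, these imply $Y_k(Tr)\le C_k$ and $Y_k(Tr')\ge-C_k$. Now
\[
D_{k+1}(\cdot)=2D_k(\cdot)-D_{k-1}(\cdot)+T^{-2}Y_k(T\,\cdot).
\]
Thus $D_{k+1}$ satisfies the hypothesis of Lemma~\ref{lem:mesh}, which completes the induction.

In particular, \eqref{eq:balance} holds for every $k$. Choose $\varphi$ equal to $1$ on $[-1,1]$ with $\int\varphi\le3$, and take $\epsilon=ck$. The first inequality in \eqref{eq:balance} then proves the proposition. \qed

\end{document}
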